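# Critical curves in the 2D Coulomb gas: the free energy without radial symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar Coulomb gas at inverse temperature $\beta=2$ in a smooth potential with no symmetry. The droplet is connected and smoothly bounded, with any number of holes, and the equilibrium density may vanish inside it. When the density vanishes on disjoint closed curves, to arbitrary finite orders, we expand the logarithm of the partition function to all orders, with explicit coefficients down to the constant term. For smooth radial potentials this proves a conjecture of Allard and Lahiry. In the absence of zeros it proves the Zabrodin–Wiegmann expansion at $\beta=2$. For an arbitrary set of zeros of finite order, we show that the correction is at most of order $n^{1/4}$ and compute its coefficient.

## 1 Introduction

The two-dimensional Coulomb gas at $\beta=2$ in a potential $Q:\mathbb C\to\mathbb R\cup\{+\infty\}$ is the system of $n$ points with law
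$$\frac1{Z_n}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^ne^{-nQ(z_j)}\,dA(z_j),\qquad dA=dx\,dy .$$
As $n\to\infty$, the points distribute according to the probability measure $\mu_Q$ that minimises
$$I_Q[\mu]=\iint\log\frac1{|z-w|}\,d\mu(z)\,d\mu(w)+\int Q\,d\mu .$$
Its support $\mathbb S$ is the droplet. If $Q$ is smooth near $\mathbb S$, then [13, 21]
$$d\mu_Q=\tfrac1\pi\varrho\,\mathbf 1_{\mathbb S}\,dA,\qquad \varrho:=\tfrac14\Delta Q=\partial\bar\partial Q .$$
The entropy is $E_Q[\mu_Q]=\int\log\varrho\,d\mu_Q$.

For $\varrho>0$, Jancovici, Manificat and Pisani [15] predicted that the coefficient of $\log n$ in $\log Z_n$ is topological, and Zabrodin and Wiegmann [23] predicted the constant term. The expansion to order $n$ is due to Leblé and Serfaty [17]. The later terms are known for radial potentials [7, 2] and for special non-radial models, notably a quadratic field with a point charge, treated by Byun, Yang and Yoo [8]. See [4] for related expansions of linear statistics, and [16] for closed surfaces, where the droplet has no edge. To our knowledge, the case of a general planar potential has remained open.

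Less is known when $\varrho$ vanishes. On closed surfaces, Marinescu and Savale [19] found the Bergman kernel expansion and the leading asymptotics of the analytic torsion. Byun [6] solved a planar model with an isolated zero.

The closest work is that of Allard and Lahiry [1]. For radial potentials whose density has a double zero on a circle, they expanded $\log Z_n$ up to $o(1)$ and discovered a term of order $n^{1/4}$. They conjectured the corresponding expansion, up to $O(\log n)$, for a zero of order $2m$. They also raised the question of what happens without radial symmetry.

Here we remove the symmetry and allow all orders of vanishing. The expansion we obtain continues to all orders in $n$.

## 2 Main results

### 2.1 Presentation of the model

Smooth means $C^\infty$ throughout. Let $\check Q(z)=\int\log|z-w|^2d\mu_Q(w)+\text{const}$, normalised so that $\check Q=Q$ on $\mathbb S$. We make three standing assumptions.

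* **(A1)** $Q$ is lower semicontinuous and smooth near $\mathbb S$. Moreover $Q>\check Q$ off $\mathbb S$, and $\liminf_{z\to\infty}Q(z)/(2\log|z|)>1$.
* **(A2)** $\mathbb S$ is the closure of a connected open set bounded by $g+1$ disjoint smooth Jordan curves.
* **(A3)** $\Delta Q>0$ on $\partial\mathbb S$, and every zero of $\Delta Q$ in $\mathbb S$ has finite order.

The *critical set* is $\mathcal Z=\{z\in\mathbb S:\Delta Q(z)=0\}$. A *critical curve of order $m\ge1$* is a smooth Jordan curve $\Gamma\subset\mathcal Z$ near which
$$\Delta Q=\gamma(s)\frac{y^{2m}}{(2m)!}+O(|y|^{2m+1}),\qquad\gamma>0,$$
where $s$ is arc length and $y$ is the signed distance to $\Gamma$.

Let $\chi=1-g$ be the Euler characteristic of $\mathbb S$. Let $\nu$ be the outer normal of $\partial\mathbb S$ and $\kappa$ its curvature, so that $\oint\kappa\,ds=2\pi\chi$. Denote by $U_0\ni\infty,U_1,\dots,U_g$ the components of $\hat{\mathbb C}\setminus\mathbb S$. Choose conformal maps $\phi_i:\mathbb D\to U_i$ for $i\geq1$, and $\phi_0:\{|w|>1\}\to U_0$ fixing $\infty$.

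Put $u=\log\varrho$, and let $u^H$ be the bounded harmonic extension of $u|_{\partial\mathbb S}$ to $\mathbb C\setminus\mathbb S$. Define
$$\begin{aligned}\mathcal F_Q^{\partial}={}&\frac1{32\pi}\int_{\mathbb C\setminus\mathbb S}|\nabla u^H|^2dA-\frac1{32\pi}\oint_{\partial\mathbb S}\partial_\nu u\,ds-\frac1{24\pi}\oint_{\partial\mathbb S}\kappa u\,ds\\&+\frac1{24\pi}\sum_{i=0}^g\int\Big|\frac{\phi_i''}{\phi_i'}\Big|^2dA+\frac16\log\frac{\prod_{i\ge1}|\phi_i'(0)|}{|\phi_0'(\infty)|}.\end{aligned}\tag{2.1}$$
Finally, with the Pearcey-like integral $\mathcal P_m$ of [1], set
$$\mathcal P_m(\theta)=\int_{\mathbb R}\exp\Big(-\theta\sum_{k=2}^{2m+2}\frac{y^k}{(2m+2-k)!\,k!}\Big)dy,$$
$$\mathfrak c_m=\frac1{4\pi(2m)!}\int_{\mathbb R}x^{2m}\log\Big(\frac{|x|^{m+1}\,\mathcal P_m(x^{2m+2})}{\sqrt{2\pi(2m)!}}\Big)dx.\tag{2.2}$$

### 2.2 Statement of results

Define $\mathcal R_n$ by
$$\log\frac{Z_n}{n!\,(2\pi)^n}=-n^2I_Q[\mu_Q]-\frac12n\log n+n\Big[\frac{\log(\pi/2)}2-\frac12E_Q[\mu_Q]\Big]+\mathcal R_n .$$

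**Theorem 2.1.** *Suppose that $\mathcal Z$ is a finite, possibly empty, disjoint union of critical curves $\Gamma_\alpha$ of orders $m_\alpha$. Put $q_\alpha=2m_\alpha+2$. Then there are constants $\mathcal A_{\alpha,l}$ and $\mathcal A_k$ such that, in the sense of complete asymptotic expansions,*
$$\begin{aligned}\mathcal R_n\sim{}&\sum_\alpha\mathfrak c_{m_\alpha}\,n^{1/q_\alpha}\int_{\Gamma_\alpha}\gamma^{1/q_\alpha}ds-\frac\chi{12}\log n+\chi\,\zeta'(-1)+\mathcal F_Q\\&+\sum_\alpha\sum_{l\ge1}\mathcal A_{\alpha,l}\,n^{-(2l-1)/q_\alpha}+\sum_{k\ge1}\mathcal A_k\,n^{-k}.\end{aligned}$$
*Here $\zeta$ is the Riemann zeta function and*
$$\mathcal F_Q=\mathcal F_Q^\partial+\frac1{48\pi}\lim_{\delta\to0}\Big[\int_{\{z\in\mathbb S:\ \operatorname{dist}(z,\mathcal Z)>\delta\}}|\nabla u|^2dA-\frac8\delta\sum_\alpha m_\alpha^2\operatorname{length}(\Gamma_\alpha)\Big].$$

The limit is Hadamard's finite part, which we denote by f.p. For radial potentials $u^H$ is locally constant and the $\phi_i$ can be taken linear. This gives the following.

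**Corollary 2.2.** *Let $Q$ be radial, with $\mathbb S=\{r_0\le|z|\le r_1\}$, and let $\mathcal Z=\{|z|=r_*\}$ be a critical curve of order $m$. Put $q=2m+2$. Then*
$$\mathcal R_n=2\pi r_*\,\mathfrak c_m\big(n\,\partial_r^{2m}\Delta Q(r_*)\big)^{1/q}-\frac\chi{12}\log n+\chi\,\zeta'(-1)+\mathcal F_Q+O(n^{-1/q}),$$
$$\mathcal F_Q=\frac1{24}\,\mathrm{f.p.}\!\int_{r_0}^{r_1}u'(r)^2\,r\,dr-\Big[\frac{r\,u'(r)}{16}+\frac{\log(r^2\varrho(r))}{12}\Big]_{r_0}^{r_1},$$
*where the boundary term at $r_0$ is omitted if $r_0=0$.*

For smooth potentials, this proves [1, Conjecture 2.12] and supplies the terms that the conjecture leaves open. For $m=1$ it sharpens the error in [1, Theorem 2.2], whose constant term, read as a finite part, agrees with ours after an integration by parts. When $\mathcal Z=\emptyset$, the constant $\mathcal F_Q$ agrees with [7] for radial $Q$ and with [8] for constant $\varrho$.

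Isolated zeros change the coefficient of $\log n$.

**Theorem 2.3.** *Suppose that $\mathcal Z$ consists of curves as in Theorem 2.1 and of finitely many further points. Assume that at the $j$-th point the leading Taylor term $P_j$ of $\Delta Q$, of degree $2m_j$, is positive away from the origin. Then*
$$\begin{aligned}\mathcal R_n={}&\sum_\alpha\mathfrak c_{m_\alpha}n^{1/q_\alpha}\int_{\Gamma_\alpha}\gamma^{1/q_\alpha}ds\\&+\Big(-\frac\chi{12}+\sum_j\frac{\int_0^{2\pi}|\nabla\log P_j(e^{i\theta})|^2d\theta}{96\pi(m_j+1)}\Big)\log n+\mathrm{const}+o(1).\end{aligned}$$

For example, a zero whose Hessian has eigenvalues $\lambda_1,\lambda_2>0$ contributes $\frac{\lambda_1+\lambda_2}{48\sqrt{\lambda_1\lambda_2}}\log n$.

The last result assumes nothing about the shape of $\mathcal Z$. In particular, it covers every interior degeneracy of a real-analytic potential.

**Theorem 2.4.** *Under (A1)–(A3) alone, with $\mathcal H^1$ the length measure,*
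$$\mathcal R_n=\mathfrak c_1\,n^{1/4}\int_{\mathcal Z}(\Delta^2Q)^{1/4}\,d\mathcal H^1+o(n^{1/4}).$$

### 2.3 Examples of potentials

Let $\mathbb S$ be as in (A2). Let $\varrho\ge0$ be smooth on $\mathbb S$ and positive on $\partial\mathbb S$, with zeros of finite order and integral $\pi$. Put $\check Q=\frac1\pi\int_{\mathbb S}\log|z-w|^2\varrho(w)\,dA(w)$.

Any smooth extension $Q$ of $\check Q|_{\mathbb S}$ satisfies $Q-\check Q\sim2\varrho\operatorname{dist}(z,\mathbb S)^2$ just outside $\mathbb S$. It can therefore be continued so that (A1) holds, and every such pair $(\mathbb S,\varrho)$ occurs.

On the unit disk, $\varrho\propto(4x^2+9y^2-1)^{2m}$ gives a critical ellipse, to which Theorem 2.1 applies. The choice $\varrho\propto(|4z^2-1|^2-1)^2$ gives a figure eight, to which Theorem 2.4 applies.

The proofs are arranged as follows. In Section 3 we fill in the complement of the droplet, which writes $Z_n$ as a partition function on the sphere divided by a product of norms. Section 4 expands these norms. Section 5 treats the sphere and reduces all three theorems to the integral of a local density. That integral is evaluated in Section 6. The results quoted from the literature are stated in Appendix A.

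## 3 Preliminaries and notations

We write $x_n\equiv y_n$ if $x_n-y_n$ has a complete expansion of the form $cn^2+\sum_{k\ge1}c_kn^{-k}$. The symbol $\lesssim$ denotes an inequality up to a constant factor. A function is *flat* on a curve if it vanishes there to infinite order. We use freely that solutions of Dirichlet problems, and hence Riemann maps, are smooth up to a smooth boundary and depend smoothly on parameters.

### 3.1 Filling the complement of the droplet

The idea of designing a density from a prescribed Hele-Shaw flow is due to Ross and Witt Nyström [20]. We need, in addition, to match a given density at the boundary.

**Lemma 3.1.** *Let $U\ni0$ be a bounded smooth Jordan domain, and let $\varrho$ be smooth and positive near $\partial U$. There is a smooth $\mathsf t:\overline U\to[0,1]$ with the following properties.*

1. *It equals $|z|^2$ near $0$ and $1$ on $\partial U$, and has no critical point other than $0$.*
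2. *The sets $\Omega_\tau=\{\mathsf t<\tau\}$, $0<\tau\le1$, are Jordan domains.*
3. *Their harmonic measures $\omega_\tau$ at $0$ satisfy $\int_0^1\omega_\tau\,d\tau=\tilde\varrho\,dA/\pi$. Here $\tilde\varrho$ is smooth and positive on $\overline U$ and equals $1$ near $0$, and $\tilde\varrho-\varrho$ is flat on $\partial U$.*

*Proof.* Let $\psi_\tau:\Omega_\tau\to\mathbb D$ be conformal, with $\psi_\tau(0)=0$ and $\psi_\tau'(0)=1/R_\tau>0$. For any $\mathsf t$ with properties 1 and 2, the coarea formula gives $\tilde\varrho=\frac12|\nabla\mathsf t|\,|\psi_\tau'|$ on $\partial\Omega_\tau$. So only the flatness has to be arranged.

Use arc length $s$ and inward distance $y$ as coordinates near $\partial U$, and seek $\partial\Omega_{1-\sigma}$ as a graph $y=Y(\sigma,s)$ with $Y(0,\cdot)=0$. The equation $\tilde\varrho=\varrho$ reads
$$\partial_\sigma Y=\frac{|\psi_{1-\sigma}'|\,|\nabla(y-Y)|}{2\varrho}\Big|_{y=Y}.$$
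The $l$-th $\sigma$-derivative of the right side at $\sigma=0$ depends only on the functions $\partial_\sigma^jY(0,\cdot)$ with $j\le l$. The equation thus determines a formal power series in $\sigma$, and Borel's lemma gives a smooth $Y$ solving it up to a flat error. Since $\partial_\sigma Y(0,\cdot)>0$, this defines $\mathsf t$ near $\partial U$.

In the coordinate $w=\psi_1(z)$, this function has positive radial derivative near the unit circle. So does $|z|^2$ in a punctured neighbourhood of the origin. Join the two by a function with positive radial derivative. ∎

Put $W_\tau=-\int_0^\tau\mathbf 1_{\Omega_\sigma}\log|\psi_\sigma|^2\,d\sigma$. This function is positive in $\Omega_\tau$ and zero outside, and
$$\tfrac14\Delta W_\tau=\tilde\varrho\,\mathbf 1_{\Omega_\tau}-\pi\tau\delta_0,\qquad\lim_{z\to0}\big(W_\tau+\tau\log|z|^2\big)=\int_0^\tau\log R_\sigma^2\,d\sigma.\tag{3.1}$$
In particular $W_\tau$ is $C^1$ away from $0$, so its gradient vanishes on $\partial\Omega_\tau$.

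Translate so that $0$ is interior to $\mathbb S$. Let $a_0=\infty$ and $z_0=1/z$. For $i\ge1$ choose $a_i\in U_i$ and let $z_i=z-a_i$. Apply Lemma 3.1 to $U_i$ in the coordinate $z_i$, with density $\varrho_i=\varrho\,|dz/dz_i|^2$, and call the resulting functions $W_{i,\tau}$. Set
$$\tilde Q=\check Q+\sum_{i=0}^gW_{i,1},\qquad\Phi=\tilde Q+\sum_{i=1}^g\log|z-a_i|^2,\qquad d=g+2 .$$
On the outer side of $\partial\mathbb S$, the difference $\tilde Q-Q$ has zero Cauchy data and a flat Laplacian, so it is flat. Together with (3.1), this shows that $\Phi$ is smooth on $\mathbb C$ and that $\Phi_0:=\Phi+d\log|z_0|^2$ is smooth at $z_0=0$. Thus $\Phi$ is a smooth metric on the line bundle $\mathcal O(d)$ over the sphere.

Put $\Phi_i=\Phi$ for $i\ge1$. From now on $\varrho=\Delta\Phi/4$ and $u=\log\varrho$ on all of $\mathbb C$, and $u_i=\log\varrho_i$. Nothing changes on $\mathbb S$, while $\varrho>0$ off $\mathcal Z$ and $u_i=0$ near $z_i=0$.

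**Lemma 3.2.** $\log Z_n(Q)=\log Z_n(\tilde Q)+O(n^{-\infty})$.

*Proof.* Let $p$ be a polynomial of degree less than $n$. By (T1) and the maximum principle,
$$|p|^2e^{-n\check Q}\lesssim n\int|p|^2e^{-nQ}dA\quad\text{on }\mathbb C.$$
Near $\mathbb S$, both $Q-\check Q$ and $\tilde Q-\check Q$ are $\gtrsim\operatorname{dist}(z,\mathbb S)^2$, and their difference is flat. Away from $\mathbb S$, both are $\gtrsim\log(2+|z|)$. Hence
$$\int\big|e^{-n(Q-\check Q)}-e^{-n(\tilde Q-\check Q)}\big|\,dA=O(n^{-\infty}).$$
The two weighted norms of $p$ therefore have ratio $1+O(n^{-\infty})$, uniformly in $p$. The claim follows because $Z_n/n!$ is the Gram determinant of $1,z,\dots,z^{n-1}$. ∎

### 3.2 Factorisation of the partition function

Let $\mathcal V_n$ be the space of polynomials of degree at most $nd-2$, with
$$\|f\|^2=\frac1\pi\int|f|^2e^{-n\Phi}dA.$$
Let $G_n(\Phi)$ be the Gram determinant of its monomials. Put $f_0=z_0^{nd-2}f$, and $f_i=f$ for $i\ge1$. The measure $|f_i|^2e^{-n\Phi_i}dA(z_i)$ does not depend on $i$. Geometrically, $\mathcal V_n$ is the space of holomorphic 1-forms with values in $\mathcal O(nd)$.

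Impose the conditions $f_i=O(z_i^k)$ one at a time: first for $i=0$ and $k=1,\dots,n-1$, then for $i=1,\dots,g$ in turn and $k=1,\dots,n$. For $0\le i\le g$ and $1\le k\le n$, define
$$h_{i,k}=\min\big\{\|f\|^2:\ f_i=z_i^{k-1}+O(z_i^k),\ f\text{ satisfies the conditions at }a_0,\dots,a_{i-1}\big\}.$$

**Lemma 3.3.** $\displaystyle\log\frac{Z_n}{n!\,\pi^n}\equiv\log G_n(\Phi)-\sum_{i=0}^g\sum_{k=1}^n\log h_{i,k}+\log h_{0,n}$.

*Proof.* Let $\Pi_i=\prod_{1\le j\le i}(z-a_j)^n$. Once all conditions are imposed, the remaining space is $\{p\,\Pi_g:\deg p<n\}$. On it, $\|p\,\Pi_g\|^2=\frac1\pi\int|p|^2e^{-n\tilde Q}dA$.

Consider the polynomials
$$z^{nd-1-k}\ \ (1\le k<n),\qquad\Pi_{i-1}z_i^{k-1}\ \ (1\le i\le g,\ 1\le k\le n),\qquad\Pi_gz^l\ \ (0\le l<n).$$
They are monic, with one of each degree, so their Gram determinant is $G_n(\Phi)$. They are also adapted to the flag defined by the conditions. Gram–Schmidt orthogonalisation along this flag gives
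$$G_n(\Phi)=\frac{Z_n(\tilde Q)}{n!\,\pi^n}\prod_{k=1}^{n-1}h_{0,k}\prod_{i=1}^g\prod_{k=1}^n|\Pi_{i-1}(a_i)|^2h_{i,k}.$$
The factors $|\Pi_{i-1}(a_i)|^2$ multiply to $e^{cn^2}$. Lemma 3.2 finishes the proof. ∎

## 4 Asymptotic expansion of the norms $h_{i,k}$

We fix $i$, work in the coordinate $z=z_i$ and drop the index. For $0<\tau\le1$, define on $\overline{\mathbb D}$
$$\ell=(u-2\log|\psi_\tau'|)\circ\psi_\tau^{-1}.$$
Let $\ell^H$ be the harmonic function with the same boundary values, and let $\bar\ell=\ell^H(0)$. Write $w=e^{x+i\theta}$, and use subscripts for derivatives. On the unit circle put $V=\frac12e^{-\ell}$, $p=\ell_x-\ell_x^H$ and $\lambda=\ell_x+2$. Finally, let
$$\mathcal B(\tau)=\frac1{32\pi}\oint V\Big[(p+2)^2-\frac{\lambda^2}3-\ell_{xx}\Big]d\theta .$$
Since $V_\theta=-V\ell_\theta$, integration by parts gives
$$\oint V\ell_\theta^2\,d\theta=\oint V\ell_{\theta\theta}\,d\theta.\tag{4.1}$$

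**Proposition 4.1.** *There are functions $e_l\in C^\infty[0,1]$, vanishing near $0$, such that uniformly for $1\le k\le n$ and $\tau=k/n$,*
$$\log h_k\sim-n\Phi(0)+\log\frac{(k-1)!}{n^k}+\sum_{l\ge-1}n^{-l}e_l(\tau).$$
*The first three are*
$$e_{-1}=\int_0^\tau\log\frac{R_\sigma^2}\sigma\,d\sigma,\qquad e_0=-\frac12(\bar\ell-\log\tau),\qquad e_1=\mathcal B-\frac1{12\tau}.$$

The approximate minimiser below is of the type introduced by Hedenmalm and Wennman [14], and Step 2 adapts an ansatz of Hedenmalm [12]. Those works assume real-analytic data, so we give a full proof.

*Proof.* Choose $\tau_0>0$ such that $\Omega_\tau=\{|z|^2<\tau\}$ for $\tau\le\tau_0$. In Steps 1–4 we take $\tau\in[\tau_0/4,1]$. All objects depend smoothly on $\tau$, and all estimates are uniform.

**Step 1: The approximate minimiser.** By (3.1),
$$\Phi-W_\tau-\tau\log|z|^2=2\operatorname{Re}\Theta\ \text{ in }\Omega_\tau,\qquad2\Theta(0)=\Phi(0)-\int_0^\tau\log R_\sigma^2\,d\sigma,$$
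with $\Theta$ holomorphic. We extend every function that is holomorphic in $\Omega_\tau$ and smooth on its closure smoothly across $\partial\Omega_\tau$. Its $\bar\partial$-derivative is then flat on that curve.

The function $W=\Phi-\tau\log|z|^2-2\operatorname{Re}\Theta$ equals $W_\tau$ in $\Omega_\tau$. It vanishes to exactly second order on $\partial\Omega_\tau$. Hence $W=X^2/2$ near this curve, where $X$ is a smooth defining function that is negative inside. Fix a thin collar $N=\{|X|<\delta\}$.

Write $\psi=\psi_\tau$. Let $S$ be holomorphic in $\Omega_\tau$, with $|S|^2=e^{\ell^H/2}\circ\psi$ and $S(0)>0$. On $\partial\Omega_\tau$ we have $|\nabla X|^2=4\varrho$, and therefore $\bar\partial X=|S|^2\,\overline{\psi'/\psi}$.

We construct functions $F_l,A_l$ holomorphic in $\Omega_\tau$, and smooth functions $\Xi_l$, with $\Xi_{-1}=0$, such that
$$\overline{F_l\,\psi'/\psi}-A_l\,\bar\partial X+\bar\partial\Xi_{l-1}=\Xi_l\,X\,\bar\partial X\quad\text{on }N.\tag{4.2}$$
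A smooth $\Xi_l$ exists as soon as the left side vanishes on $\partial\Omega_\tau$. That condition prescribes $\overline{F_l/S}-A_lS$ on the curve, and it is solved by splitting a Fourier series in $\theta$. We take $F_0=S/S(0)$ and $A_0=1/(S(0)S)$, and we normalise $F_l(0)=0$ for $l\ge1$.

Fix $L\geq1$ and put $F=\sum_{l\le L}n^{-l}F_l$. Define $A$ and $\Xi$ in the same way. Let $\eta$ be a cutoff equal to $1$ on $\Omega_\tau\cup N$ and supported slightly beyond. Set
$$\hat f=\eta\,F\,\frac{\psi'}\psi\,z^ke^{n\Theta}.$$
Then $\hat f=e^{n\Theta(0)}z^{k-1}+O(z^k)$ and $|\hat f|^2e^{-n\Phi}=\eta^2|F\psi'/\psi|^2e^{-nW}$. In particular, the mass of $\hat f$ outside $N$ is exponentially small.

**Step 2: Almost orthogonality.** We claim that
$$|\langle f,\hat f\rangle|\lesssim n^{-L}\|f\|\qquad\text{for all }f\in\mathcal V_n\text{ with }f=O(z^k).\tag{4.3}$$
The function $\tilde f=fz^{-k}e^{-n\Theta}$ is holomorphic in $\Omega_\tau$. By (T1), $|\tilde f|e^{-nW/2}\lesssim\sqrt n\,\|f\|$ on $N$. Put
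$$\Psi=A\int_{\sqrt nX}^\infty e^{-t^2/2}dt+n^{-1/2}\,\Xi\,e^{-nW}.$$
By (4.2), we have on $N$
$$-n^{-1/2}\,\bar\partial(\tilde f\Psi)=f\,\overline{\hat f}\,e^{-n\Phi}+O(n^{-L}\|f\|).$$
Indeed, the terms containing $\bar\partial A$ or $\bar\partial\Theta$ vanish for $X<0$. For $X>0$ they carry both a flat factor and a factor $O(e^{-nW})$.

Now apply Stokes' theorem on $N$. On the outer boundary $\Psi=O(e^{-nW})$. On the inner boundary $\Psi=\sqrt{2\pi}A+O(e^{-nW})$, and $\oint\tilde fA\,dz=0$ by Cauchy's theorem. This proves (4.3).

**Step 3: Correction to a polynomial.** Flatness gives $\|\bar\partial\hat f\|=O(n^{-\infty})$. In the original coordinate on $\mathbb C$, consider the weight
$$\varphi=n\Big(\Phi-W_{i,\tau}-\sum_{j\ne i}W_{j,1}\Big)\le n\Phi.$$
It is subharmonic by (3.1). Where $\bar\partial\hat f\ne0$, we have $\varphi=n\Phi$ and $\Delta\varphi\gtrsim n$. By (T2) there is $v$ with $\bar\partial v=\bar\partial\hat f$ and $\int|v|^2e^{-\varphi}dA=O(n^{-\infty})$.

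The poles of the $W$'s force $v_i=O(z_i^k)$ and $v_j=O(z_j^n)$ for $j\neq i$. Hence $f^\sharp=\hat f-v$ lies in $\mathcal V_n$, and $e^{-n\Theta(0)}f^\sharp$ is a competitor for $h_k$. Every other competitor has the form $e^{-n\Theta(0)}(f^\sharp+f)$ with $f$ as in (4.3). For such $f$ we get $\|f^\sharp+f\|^2\ge\|f^\sharp\|^2-O(n^{-2L})$. Thus
$$h_k=e^{-2n\Theta(0)}\big(\|\hat f\|^2+O(n^{-2L})\big).$$

**Step 4: Laplace's method.** Up to $O(n^{-\infty})$, we have $\|\hat f\|^2=\frac1\pi\iint_N|F|^2e^{-nW}dx\,d\theta$. For $x\le0$, $W_{xx}+W_{\theta\theta}=4e^{\ell+2x}$. At $x=0$ we have $W=W_x=0$, and so
$$W_{xx}=\frac2V,\qquad\frac{W_{xxx}}{W_{xx}}=\lambda,\qquad\frac{W_{xxxx}}{W_{xx}}=\lambda^2+\ell_{xx}-\ell_{\theta\theta}-\ell_\theta^2 .$$
Also $|F_0|^2=e^{(\ell^H-\bar\ell)/2}$. Laplace's method in $x$ gives a complete expansion in powers of $1/n$,
$$\|\hat f\|^2=\sqrt{2\pi/n}\;e^{-\bar\ell/2}\big(1+c_1/n+\cdots\big).$$
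The term $F_1$ does not contribute to $c_1$, because $F_1/F_0$ has mean zero on the circle. Hence
$$c_1=\frac1{4\pi}\oint V\Big[\frac{(\ell^H_x)^2}8-\frac{\ell_{\theta\theta}}4-\frac{\lambda\ell_x^H}4+\frac{5\lambda^2}{24}-\frac{\lambda^2+\ell_{xx}-\ell_{\theta\theta}-\ell_\theta^2}8\Big]d\theta .$$
The $\theta$-derivatives cancel by (4.1), and $\lambda-\ell^H_x=p+2$. So $c_1=\mathcal B$. Stirling's series now gives the stated expansion for $\tau\ge\tau_0/4$.

**Step 5: Small $\tau$.** On $|z|^2<\tau_0$ we can write $\Phi=|z|^2+2\operatorname{Re}\Theta$, with a new holomorphic $\Theta$. For $\tau\le\tau_0/2$ take $\hat f=\eta\,z^{k-1}e^{n\Theta}$, where $\eta$ is a radial cutoff in this disk, equal to $1$ on $|z|^2\le3\tau_0/4$.

The left side of (4.3) now vanishes by angular integration, and $\|\bar\partial\hat f\|\lesssim e^{-cn}\|\hat f\|$. The argument of Step 3 yields
$$h_k=e^{-n\Phi(0)}(k-1)!\,n^{-k}\big(1+O(e^{-cn})\big).$$
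Comparing the two expansions shows that every $e_l$ vanishes on $[\tau_0/4,\tau_0/2]$. We extend them by zero. ∎

To sum over $k$, we show that $\mathcal B$ is a total derivative. Put
$$\mathcal D=\int_{\mathbb D}|\nabla(\ell-\ell^H)|^2dA,\qquad\mathcal C=\int_{\Omega_\tau}\Delta u\,dA,\qquad\mathcal L=\int_{\mathbb D}|\nabla\ell|^2dA+8\pi\bar\ell,$$
$$\mathcal K=\frac{\mathcal D-\mathcal C}{32\pi}-\frac{\mathcal L}{96\pi}.$$

**Lemma 4.2.** $\displaystyle\mathcal B=\frac d{d\tau}\Big(\mathcal K+\frac14\bar\ell-\frac16\log R_\tau\Big)$.

*Proof.* Dots denote $\tau$-derivatives, and $\oint$ is taken with respect to $d\theta$. Write $\partial_\tau\psi_\tau^{-1}=wP\,(\psi_\tau^{-1})'$ with $P$ holomorphic in $\mathbb D$. Property 3 of Lemma 3.1 says that $\operatorname{Re}P=V$ on the circle. We extend $V$ to the disk as $\operatorname{Re}P$. Differentiating integrals over the moving domain (Hadamard's formula) gives
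$$\frac{\dot R}R=\frac1{2\pi}\oint V,\qquad\dot{\mathcal C}=\oint V(\ell_{xx}+\ell_{\theta\theta}),\qquad\dot{\mathcal D}=\oint Vp^2 .$$
Regard $\mathbf v=wP$ as a vector field. Then $\dot\ell=\mathbf v\cdot\nabla\ell+\operatorname{div}\mathbf v$, and $\operatorname{div}\mathbf v=2V+2V_x$ is harmonic. Using $(\operatorname{Im}P)_\theta=V_x$, we find
$$2\pi\frac{d\bar\ell}{d\tau}=\oint(V\ell_x-V_x\ell+2V)=\oint V(p+2).$$
Since $\mathbf v$ is conformal, $2\nabla\ell\cdot\nabla(\mathbf v\cdot\nabla\ell)=\operatorname{div}(\mathbf v|\nabla\ell|^2)$. Therefore
$$\frac d{d\tau}\int_{\mathbb D}|\nabla\ell|^2dA=\oint V(\ell_x^2+\ell_\theta^2)+4\oint(V_x\ell-V\ell_{\theta\theta}).$$
With (4.1), these identities give $\dot{\mathcal L}+3\dot{\mathcal C}=\oint V(\lambda^2+3\ell_{xx}+4)$. The derivative in the lemma is thus
$$\frac1{32\pi}\oint V\Big[p^2-\frac{\lambda^2}3-\ell_{xx}-\frac43+4(p+2)-\frac83\Big]=\mathcal B.\qquad∎$$

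From now on $\mathcal K_i$, $\ell_i$ and so on denote the values at $\tau=1$ for the component $U_i$. Let $E_i=\frac1\pi\int_{U_i}\varrho_iu_i\,dA(z_i)$.

**Corollary 4.3.** *We have*
$$\sum_{k=1}^n\log h_{i,k}\equiv\frac n2\log\frac{2\pi}n-\frac n2E_i-\frac{\log n}{12}+\zeta'(-1)+\mathcal K_i,$$
$$\log h_{0,n}\equiv-n\Phi_0(0)+n\int_0^1\log R_{0,\tau}^2\,d\tau+\frac12\log\frac{2\pi}n-\frac{\bar\ell_0}2 .$$

*Proof.* The second formula is Proposition 4.1 at $\tau=1$. For the first, sum over $k$ using (T5).

The $e_l$ contribute $\frac12e_{-1}(1)+\int_0^1e_0$ at order $n$. This equals $-E_i/2$, because $\bar\ell=\int u\,d\omega_\tau+\log R_\tau^2$.

At order $1$ they contribute $\frac1{12}e_{-1}'(1)+\frac12e_0(1)+\int_0^1e_1$. This equals $\mathcal K_i$, because the primitive in Lemma 4.2 is $\frac1{12}\log\tau$ for small $\tau$. ∎

## 5 Asymptotic expansion of $Z_n$

### 5.1 Positive density on the sphere

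For a smooth metric $\Phi$ on $\mathcal O(d)$, put $E(\Phi)=\frac1\pi\int_{\mathbb C}\varrho u\,dA$. When its curvature is positive, also put
$$\mathcal I(\Phi)=\lim_{r\to\infty}\Big(\int_{|z|<r}|\nabla u|^2dA-32\pi\log r\Big).$$
The following is the expansion of [16], normalised on the sphere.

**Lemma 5.1.** *If $\Phi$ has positive curvature on the whole sphere, then*
$$\log G_n(\Phi)\equiv\frac{nd-1}2\log\frac{2\pi}n+n\Big(\Phi_0(0)-\frac{E(\Phi)}2\Big)-\frac{\log n}6+2\zeta'(-1)+\frac{\mathcal I(\Phi)}{48\pi}+\frac{u_0(0)}3+\frac14 .$$

*Proof.* For $\Phi=d\log(1+|z|^2)$ we have
$$G_n=\prod_{k=1}^{nd-1}\frac{(k-1)!\,(nd-k-1)!}{(nd-1)!}.$$
In this case $E=d\log d-2d$, $\mathcal I=-16\pi$, $u_0(0)=\log d$ and $\Phi_0(0)=0$, and the formula follows from (T5).

Join this metric to a general one by a segment, with velocity $\eta$. Along it, $\frac d{ds}\log G_n=-\frac n\pi\int\eta K_n\,dA$, with $K_n$ as in (T3). We have $\dot u=\Delta\eta/(4\varrho)$, and $u=-4\log|z|+u_0$ near infinity. Green's formula then gives
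$$-\frac1{8\pi}\int\eta\,\Delta u\,dA=\eta(\infty)-\frac{\dot E}2,\qquad-\frac1{96\pi}\int\eta\,\Delta\Big(\frac{\Delta u}\varrho\Big)dA=\frac{\dot{\mathcal I}}{48\pi}+\frac{\dot u_0(0)}3.$$
Insert (T3) and integrate along the segment. ∎

### 5.2 A local density

Let $b\ge0$ be smooth on $\mathbb R^2$, with derivatives of polynomial growth. Let $\mathbf A_b(\xi)=\xi^\perp\int_0^1b(r\xi)\,r\,dr$, a vector field with curl $b$. Let $\beta$ be the Brownian loop at $0$ of duration $1$, with generator $\Delta$. Define, with a Stratonovich integral,
$$\Lambda[b]=\int_0^1b(\beta_s)\,ds+i\int_0^1\mathbf A_b(\beta_s)\circ d\beta_s,\qquad k_t[b]=\frac1{4\pi t}\,\mathbb E\,e^{-t\Lambda[b(\sqrt t\,\cdot)]}.$$
By (T4), $k_t[b]$ is the heat kernel of $(-i\nabla-\mathbf A_b)^2+b$ at $(0,0)$. Set
$$\mathcal T[b]=\frac{b(0)}{4\pi}\big(\log b(0)+c_0\big)-\int_0^\infty\Big(k_t[b]-\frac1{4\pi t}+\frac{b(0)}{4\pi}\mathbf 1_{t<1}\Big)\frac{dt}t,$$
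with $c_0$ chosen so that $\mathcal T[1]=0$. This functional is rotation invariant, and the substitution $t\mapsto r^2t$ gives
$$\mathcal T[r^2b(r\,\cdot)]=r^2\,\mathcal T[b],\qquad r\in\mathbb R\setminus\{0\}.\tag{5.1}$$
In particular, $\mathcal T$ vanishes on constants.

To control large $t$ we use a doubling condition, in the spirit of [9]:

> **(D)** For all disks $D\subset D'$ of radii $\rho\le\rho'$, the inequality $b\ge c(\rho/\rho')^M\sup_{D'}b$ holds on a subset of $D$ of area at least $c\rho^2$.

With fixed $c$ and $M$, this condition is preserved by translations, dilations, positive multiples and locally uniform limits. We combine it with the following form of Poincaré's inequality. If $b\gtrsim\rho^{-2}$ on a fixed proportion of a disk $D$ of radius $\rho$, then
$$\int_D\big(|\nabla f|^2+b|f|^2\big)dA\gtrsim\rho^{-2}\int_D|f|^2dA.\tag{5.2}$$

Call a family $b_p\geq0$, jointly smooth in a parameter $p$ and in $\xi$, *tame* if the following hold uniformly in $p$:

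* every derivative in $(p,\xi)$ is bounded by a polynomial in $|\xi|$;
* condition (D) holds;
* $\sup_{|\xi|\le1}b_p\gtrsim1$.

**Lemma 5.2.** *For a tame family, $\mathcal T[b_p]-\frac1{4\pi}b_p(0)\log b_p(0)$ is smooth in $p$ and may be differentiated under the integral and the expectation. Its derivatives of all orders $\ge0$ are bounded in terms of the constants of tameness.*

*Proof.* The map $\Lambda$ is linear. By the Burkholder–Davis–Gundy inequality, every $L^q$ norm of $\Lambda[b]$ is bounded by any polynomially weighted $C^1$ norm of $b$. Moreover $\operatorname{Re}\Lambda[b]\ge0$ for $b\geq0$, and $\mathbb E\Lambda[1]=1$. For $t\le1$, Taylor's formula therefore gives
$$4\pi t\,k_t[b_p]=1-tb_p(0)+O(t^{3/2}),$$
and the same holds after differentiation in $p$.

For $t\ge1$, each derivative in $p$ produces factors whose moments grow polynomially in $t$. By the Cauchy–Schwarz inequality, it suffices to prove that
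$$\mathbb E\exp\Big(-t\int_0^1b_p(\sqrt t\,\beta_s)\,ds\Big)=O(t^{-\infty}).\tag{5.3}$$
Let $\vartheta=M/(M+2)$ and $L\ge1$. Cover the disk $D(0,L)$ with bounded overlap by disks of radius $\rho=L^\vartheta$, so that $(\rho/L)^M=\rho^{-2}$. By (D) and (5.2), the lowest Dirichlet eigenvalue of $-\Delta+b_p$ on $D(0,L)$ is $\gtrsim L^{-2\vartheta}$.

Split the expectation according to whether $\sqrt t\,\beta$ leaves $D(0,L)$. This bounds the left side of (5.3) by $Ce^{-cL^2/t}+te^{-c(t-1)L^{-2\vartheta}}$. Take $L=t^{1/(1+\vartheta)}$. ∎

We return to the metric $\Phi$ of Section 3. Let $B$ be a smooth function on $\mathbb C$ that equals $2\varrho$ on a large disk containing $\mathbb S$, is positive off $\mathcal Z$, and is constant near infinity. By (A3), $\sum_{l\le M}|\nabla^lB|\gtrsim1$ for some $M$.

The Taylor polynomial of degree $M$ of $B(z+\rho\,\cdot)$ thus has norm $\gtrsim\rho^M$, while the remainder is $O(\rho^{M+1})$. It follows that for $\rho\le1$ and each $j$,
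$$\rho^j\sup_{D(z,\rho)}|\nabla^jB|\lesssim\sup_{D(z,\rho)}B\asymp\sum_{l\le M}\rho^l|\nabla^lB(z)|.\tag{5.4}$$
This gives (D) for $B$ when $\rho\le1$. Larger disks follow by packing them with unit disks, since $B$ is bounded. Define
$$\mathcal T_n(z)=\mathcal T[nB(z+\cdot)].$$

**Lemma 5.3.** *Locally uniformly off $\mathcal Z$, we have $\mathcal T_n\sim\sum_{k\ge0}n^{-k}T_k$. There are universal constants $\alpha_1,\alpha_2$ such that*
$$T_0=\alpha_1|\nabla\log B|^2+\alpha_2\,\Delta\log B .$$

*Proof.* By (5.1), $\mathcal T_n(z)=\hbar^{-2}\mathcal T[B(z+\hbar\,\cdot)]$ with $\hbar=n^{-1/2}$. By Lemma 5.2, $\mathcal T[B(z+\hbar\,\cdot)]$ is smooth in $(z,\hbar)$. It is even in $\hbar$ and vanishes at $\hbar=0$, which gives the expansion.

Two differentiations at $\hbar=0$ show that $T_0$ is a quadratic form in $\nabla B$ plus a linear form in $\nabla^2B$, with coefficients depending only on $B(z)$. By rotation invariance, $T_0=c_1(B)|\nabla B|^2+c_2(B)\Delta B$. As a limit for $n\to\infty$, $T_0$ is unchanged when $B$ is multiplied by a constant. Hence $c_1\propto B^{-2}$ and $c_2\propto B^{-1}$. ∎

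### 5.3 Reduction to the local density

Let $\eta$ be smooth with compact support in the interior of $\mathbb S$, and such that $\Phi^+=\Phi+\eta$ has positive curvature. A small multiple of $|z|^2$, cut off outside a neighbourhood of $\mathcal Z$, will do. Define $u^+$, $B^+=B+\frac12\Delta\eta$ and $\mathcal T_n^+$ accordingly.

**Lemma 5.4.** $\displaystyle\log\frac{G_n(\Phi)}{G_n(\Phi^+)}\equiv-\frac n2\big(E(\Phi)-E(\Phi^+)\big)+\int_{\mathbb S}(\mathcal T_n-\mathcal T_n^+)\,dA$.

*Proof.* **Step 1: The anomaly formula.** This step is the standard computation for Quillen metrics [3, 16]. Give the sphere a conformal metric that is Euclidean near $\mathbb S$. Let $\mathsf D_0$ be the $\bar\partial$-operator on $(1,0)$-forms with values in $\mathcal O(nd)$, with weight $e^{-n\Phi}$. Normalise it so that $\mathsf D_0\mathsf D_0^*$ has principal part $-\Delta$.

Put $\mathsf D_s=e^{-ns\eta/2}\mathsf D_0e^{ns\eta/2}$ and $H_s=\mathsf D_s\mathsf D_s^*$. By the Bochner–Kodaira identity, $H_s=\nabla^*\nabla+nB_s$. Here $nB_s\geq0$ is the curvature of the connection $\nabla$, and $B_s=B+\frac s2\Delta\eta$ near $\mathbb S$. In particular $H_s>0$. Near $\mathbb S$ we also have $\mathsf D_s^*\mathsf D_s=\nabla^*\nabla-nB_s$.

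Since $\partial_s\mathsf D_s=\frac n2(\mathsf D_s\eta-\eta\mathsf D_s)$, cyclicity of the trace gives
$$\partial_s\operatorname{Tr}e^{-tH_s}=nt\,\sigma'(t),\qquad\sigma(t):=\operatorname{Tr}\big(\eta\,e^{-t\mathsf D_s^*\mathsf D_s}\big)-\operatorname{Tr}\big(\eta\,e^{-tH_s}\big).$$
The short-time heat expansion gives $\sigma(0+)=\frac n{2\pi}\int\eta B_s\,dA$. As $t\to\infty$, only the projection on $\ker\mathsf D_s$ survives, so $n\sigma(\infty)=-\partial_s\log G_n(\Phi+s\eta)$. Integrating in $t$ and $s$,
$$\log\frac{G_n(\Phi)}{G_n(\Phi^+)}=cn^2-\int_0^\infty\big(\operatorname{Tr}e^{-tH_0}-\operatorname{Tr}e^{-tH_1}\big)\frac{dt}t.\tag{5.5}$$

**Step 2: Localisation.** Let $\rho=n^{-1/(M+2)}$. Apply (5.2) on disks of radius $\rho$, together with the diamagnetic inequality. This shows that $H_0$, $H_1$ and the planar operators with fields $nB$, $nB^+$ are all $\gtrsim\rho^{-2}$. Their diagonal heat kernels are therefore $\lesssim(1+t^{-1})e^{-ct/\rho^2}$, and the times $t\ge\rho$ contribute $O(n^{-\infty})$.

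For $t\le\rho$ we use (T4). Since the potentials are nonnegative, loops that travel a fixed distance contribute $O(e^{-c/t})$, uniformly in $n$. Up to this error, the diagonal kernels of $H_0$ and $H_1$ agree off $\mathbb S$, and on $\mathbb S$ they agree with the planar ones. So the integral in (5.5) equals
$$\int_0^\infty\!\!\int_{\mathbb S}\big(k_t[nB(z+\cdot)]-k_t[nB^+(z+\cdot)]\big)\,dA\,\frac{dt}t+O(n^{-\infty}).$$
Insert the definition of $\mathcal T$ and use $\int_{\mathbb S}B\,dA=\int_{\mathbb S}B^+dA$. ∎

Lemma 5.4 applies equally to two positively curved metrics. Choose such a pair with different values of $\mathcal I$, for instance by taking $\eta$ small and rapidly oscillating. Comparison with Lemmas 5.1 and 5.3 then gives
$$\alpha_1=\frac1{48\pi}.$$
The value of $\alpha_2$ will not be needed.

**Proposition 5.5.** *Under (A1)–(A3),*
$$\mathcal R_n\equiv-\frac\chi{12}\log n+\chi\,\zeta'(-1)+\mathcal F_Q^\partial+\int_{\mathbb S}\mathcal T_n\,dA-\alpha_2\oint_{\partial\mathbb S}\partial_\nu u\,ds .$$

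*Proof.* We combine Lemma 3.3, Corollary 4.3, Lemma 5.4, and Lemma 5.1 for $\Phi^+$. By Lemma 5.3,
$$\int_{\mathbb S}\mathcal T_n^+dA\equiv\frac1{48\pi}\int_{\mathbb S}|\nabla u^+|^2dA+\alpha_2\oint_{\partial\mathbb S}\partial_\nu u\,ds.$$
The multiples of $\log\frac{2\pi}n$, of $\log n$ and of $\zeta'(-1)$ add up to $\frac n2\log\frac{2\pi}n-\frac\chi{12}\log n+\chi\zeta'(-1)$.

On $U_0$ we have $u=u_0+4\log|z_0|$ and $\int\log|z_0|\,d\omega_\tau=\log R_{0,\tau}$. Hence
$$E(\Phi)=E_Q[\mu_Q]+\sum_iE_i+2\int_0^1\log R_{0,\tau}^2\,d\tau,$$
and the other terms of order $n$ add up to $-\frac n2E_Q[\mu_Q]$. As $u_0(0)=0$, it remains to prove that
$$\frac1{48\pi}\Big(\mathcal I(\Phi^+)-\int_{\mathbb S}|\nabla u^+|^2dA\Big)+\frac14-\sum_i\mathcal K_i-\frac{\bar\ell_0}2=\mathcal F_Q^\partial.\tag{5.6}$$

In the disk coordinate $w$, we have $u=u^H+(\ell_i-\ell_i^H)$ on $U_i$ for $i\ge1$. On $U_0$ we have $u=u^H+(\ell_0-\ell_0^H)+4\log|w|$, with $\ell_0(0)=2\log R_{0,1}$. Green's formula gives
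$$\mathcal I(\Phi^+)-\int_{\mathbb S}|\nabla u^+|^2dA=\int_{\mathbb C\setminus\mathbb S}|\nabla u^H|^2dA+\sum_i\mathcal D_i+16\pi\bar\ell_0,$$
$$\sum_i\mathcal C_i=-\oint_{\partial\mathbb S}\partial_\nu u\,ds-8\pi,\qquad\mathcal L_i=\mathcal D_i+\int_{\mathbb D}|\nabla\ell_i^H|^2dA+8\pi\bar\ell_i .$$
The $\mathcal D_i$ cancel, and the left side of (5.6) becomes
$$\frac1{48\pi}\int_{\mathbb C\setminus\mathbb S}|\nabla u^H|^2dA-\frac1{32\pi}\oint_{\partial\mathbb S}\partial_\nu u\,ds+\frac1{96\pi}\sum_i\Big(\int_{\mathbb D}|\nabla\ell_i^H|^2dA\pm8\pi\bar\ell_i\Big),$$
with the lower sign for $i=0$ only.

We may take $a_i=\phi_i(0)$ for $i\geq1$. Up to a rotation, and the inversion $w\mapsto1/w$ when $i=0$, we then have $\ell_i^H=u^H\circ\phi_i+2\log|\phi_i'|$. On the unit circle, $(1+\partial_r\log|\phi_i'|)\,d\theta=\mp\kappa\,ds$. By Green's formula, the $i$-th bracket therefore equals
$$\int_{U_i}|\nabla u^H|^2dA-4\oint_{\partial U_i}\kappa u\,ds+4\int\Big|\frac{\phi_i''}{\phi_i'}\Big|^2dA\pm16\pi\log|\phi_i'|,$$
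where the last derivative is taken at $0$, or at $\infty$ when $i=0$. This proves (5.6). ∎

## 6 Contribution of the critical set

It remains to expand $\int_{\mathbb S}\mathcal T_n\,dA$. In every case below this integral is $O(n^{1/4})$. By (T6), the multiple of $n^2$ hidden in Proposition 5.5 is therefore zero.

### 6.1 Proof of Theorem 2.1

Away from $\mathcal Z$, Lemma 5.3 applies. Fix a critical curve $\Gamma$ of order $m$, and put $q=2m+2$ and $\varepsilon=n^{-1/q}$. Write nearby points as $z=z(s)+y\nu(s)$ with $|y|\le y_0$, so that $dA=(1+\kappa y)\,dy\,ds$. Here $\nu$ and $\kappa$ refer to $\Gamma$.

**Step 1: Two rescalings.** Let $B_{s,y}(\xi)=y^{-2m}B(z(s)+y\xi)$. By Taylor's formula with integral remainder, this is smooth across $y=0$, with derivatives of polynomial growth in $\xi$. Moreover
$$B_{s,0}(\xi)=\frac{\gamma(s)}{2\,(2m)!}(\xi\cdot\nu)^{2m}.$$
The families $B_{s,\varepsilon}(Y\nu+\cdot)$, for bounded $Y$, and $B_{s,y}(\nu+\hbar\,\cdot)$, for $|\hbar|\le1$, are thus tame.

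For the first family, (5.1) gives
$$\mathcal T_n(z)=\varepsilon^{-2}J_{\rm in}(s,y/\varepsilon,\varepsilon),\qquad J_{\rm in}(s,Y,\varepsilon):=\mathcal T[B_{s,\varepsilon}(Y\nu+\cdot)].\tag{6.1}$$
The value $B_{s,\varepsilon}(Y\nu)$ is $Y^{2m}$ times a smooth positive function. By Lemma 5.2, $J_{\rm in}$ is therefore smooth in $\varepsilon$, with jointly continuous derivatives. Also $J_{\rm in}(s,-Y,-\varepsilon)=J_{\rm in}(s,Y,\varepsilon)$.

For the second family, $\mathcal T[B_{s,y}(\nu+\hbar\,\cdot)]$ is smooth, even in $\hbar$, and zero at $\hbar=0$. By Whitney's theorem on even functions, it equals $\hbar^2J_{\rm out}(s,y,\hbar^2)$ with $J_{\rm out}$ smooth. Apply (5.1) with $r=y\hbar$ and $\hbar^2=(\varepsilon/y)^q$ to get
$$\mathcal T_n(z)=y^{-2}J_{\rm out}\big(s,y,(\varepsilon/y)^q\big),\qquad\varepsilon\le|y|\le y_0.\tag{6.2}$$
In particular $y^{-2}J_{\rm out}(s,y,0)=T_0(z)$, and $|\mathcal T_n|\lesssim(y^2+\varepsilon^2)^{-1}$.

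**Step 2: Integration across the curve.** What follows is a simple case of the singular asymptotics lemma [5]. By (6.1), the region $|y|\le\varepsilon$ contributes $\varepsilon^{-1}$ times a smooth even function of $\varepsilon$.

The region $\varepsilon\le|y|\le y_0$ contributes $\int_\varepsilon^{y_0}y^{-2}J(y,(\varepsilon/y)^q)\,dy$, where
$$J(y,v)=\sum_\pm\int_\Gamma(1\pm\kappa y)\,J_{\rm out}(s,\pm y,v)\,ds$$
is smooth and even in $y$. For any $L\geq1$, Taylor's formula gives
$$J(y,v)=\sum_{k<L}v^kJ_k(y)+v^L\sum_{0\le2l\le qL}y^{2l}\tilde J_l(v)+O(v^Ly^{qL+2}),$$
with each $J_k$ even. The three parts contribute as follows.

* The remainder contributes $O(n^{-L})$.
* The term with $\tilde J_l$ contributes $\varepsilon^{2l-1}\int_1^{y_0/\varepsilon}Y^{2l-2-qL}\tilde J_l(Y^{-q})\,dY=c\,\varepsilon^{2l-1}+O(n^{-L})$.
* The term with $J_k$ contributes $n^{-k}\int_\varepsilon^{y_0}y^{-2-qk}J_k(y)\,dy$. The integrand expands in even powers of $y$, so no logarithm appears. The result is $n^{-k}$ times the finite part of the integral, plus a series in $\varepsilon^{-1},\varepsilon,\varepsilon^3,\dots$

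Thus only the powers $\varepsilon^{2l-1}$ and $n^{-k}$ occur, with $l,k\ge0$. The constant term of $\int_{\mathbb S}\mathcal T_n\,dA$ is $\mathrm{f.p.}\int_{\mathbb S}T_0\,dA$.

The flux $\int_\Gamma[(1+\kappa y)\partial_yu]_{y=-\delta}^{y=\delta}\,ds$ is odd in $\delta$. Hence $\mathrm{f.p.}\int_{\mathbb S}\Delta u\,dA=\oint_{\partial\mathbb S}\partial_\nu u\,ds$, and $\alpha_2$ cancels in Proposition 5.5. What remains is the constant $\mathcal F_Q$.

By dominated convergence and (5.1), the coefficient of $\varepsilon^{-1}$ is
$$\int_\Gamma\int_{\mathbb R}J_{\rm in}(s,Y,0)\,dY\,ds=\tilde{\mathfrak c}_m\int_\Gamma\gamma^{1/q}ds,\qquad\tilde{\mathfrak c}_m:=\int_{\mathbb R}\mathcal T\Big[\frac{(Y+\xi_2)^{2m}}{2\,(2m)!}\Big]dY.\tag{6.3}$$
This proves the theorem with $\tilde{\mathfrak c}_m$ in place of $\mathfrak c_m$.

**Step 3: The universal constant.** One example suffices to identify $\tilde{\mathfrak c}_m$. Let $P(y)=y^q/q!$ and $Q(z)=\log|z|+P(\log|z|)$. The droplet is the annulus $|P'(\log|z|)|\le1$. The unit circle is a critical curve of order $m$ with $\gamma=1$, and (A1)–(A3) hold. By rotational symmetry,
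$$\log\frac{Z_n}{n!\,(2\pi)^n}=n\log\varepsilon+\sum_{k=1}^n\mathsf g\big(\varepsilon(2k-n)\big),\qquad\mathsf g(t):=\log\int_{\mathbb R}e^{ty-P(y)}dy .$$
The function $\mathsf g$ is even and convex, and $\varepsilon\,\mathsf g'(n\varepsilon)=O(1)$. By the trapezoidal rule, the sum is $\frac1{2\varepsilon}\int_{-n\varepsilon}^{n\varepsilon}\mathsf g\,dt+O(1)$.

Substitute $t=P'(x)$, so that $|x|\le c/\varepsilon$. The change of variable $y\mapsto x(1+y)$ in $\mathsf g$ gives
$$\mathsf g(P'(x))=xP'(x)-P(x)+\frac12\log\frac{2\pi}{P''(x)}+\log\frac{|x|^{m+1}\mathcal P_m(x^q)}{\sqrt{2\pi(2m)!}}.$$
All terms but the last integrate exactly to a combination of $n^2$, $n\log n$ and $n$. The last is $O(x^{-q})$ at infinity by Laplace's method, so it contributes $2\pi\mathfrak c_m\varepsilon^{-1}+O(1)$. Comparison with (6.3) gives $\tilde{\mathfrak c}_m=\mathfrak c_m$. ∎

### 6.2 Proof of Theorem 2.3

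Consider an isolated zero with leading term $P_j$ of degree $2m$. Step 1 above applies unchanged, with $z(s)$ equal to that point and $\nu=e^{is}$. Now $y>0$ and $dA=y\,dy\,ds$.

By (6.1), the contribution of $y\le\varepsilon$ converges to a constant. In (6.2), omitting $s$, write
$$J_{\rm out}(y,v)=J_{\rm out}(y,0)+J_{\rm out}(0,v)-J_{\rm out}(0,0)+O(yv).$$
The region $\varepsilon\le y\le y_0$ then contributes
$$\log\frac1\varepsilon\int_0^{2\pi}J_{\rm out}(s,0,0)\,ds+\mathrm{const}+o(1).$$
By Lemma 5.3, $J_{\rm out}(s,0,0)=\frac1{48\pi}|\nabla\log P_j(e^{is})|^2+\alpha_2\,\partial_s^2\log P_j(e^{is})$. The last term integrates to zero, and $\log(1/\varepsilon)=\log n/(2m+2)$. ∎

### 6.3 Proof of Theorem 2.4

Let $r(z)$ be the largest $r\le1$ such that $|B-B(z)|\le B(z)/2$ on $D(z,r)$. Define $\mathsf l(z)$ by $n\,\mathsf l^2\sup_{D(z,\mathsf l)}B=1$.

**Step 1: The bound $|\mathcal T_n|\lesssim\min(\mathsf l^{-2},r^{-2})$.** By (5.4) and (D), the functions $n\mathsf l^2B(z+\mathsf l\,\cdot)$ are tame with uniform constants. So $|\mathcal T_n|\lesssim\mathsf l^{-2}$.

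For $z\notin\mathcal Z$, the families $b_\hbar=B(z+\hbar r\,\cdot)/B(z)$, $|\hbar|\le1$, are also uniformly tame. Hence $|\mathcal T[b_\hbar]|\lesssim\hbar^2$. If $nr^2B(z)\ge1$, the choice $\hbar^{-2}=nr^2B(z)$ gives $|\mathcal T_n|\lesssim r^{-2}$. Otherwise $\mathsf l\ge r/2$, and the same bound holds.

**Step 2: The set $\{r\le\delta\}$ has area $O(\delta)$.** Let $\delta$ be small and $r(z)\le\delta$. Taylor's formula and the lower bound on $\sum_{l\le M}|\nabla^lB|$ give
$$B(z)\lesssim\sum_{1\le j\le M}\delta^j|\nabla^jB(z)|.\tag{6.4}$$
In particular, $z$ is close to $\mathcal Z$.

At a given point of $\mathcal Z$, choose $M+1$ pairwise non-parallel directions $e$ along which $B$ vanishes to finite order. Then $|\nabla^jB|\lesssim\sum_e|\partial_e^jB|$ for $j\le M$. By Malgrange's preparation theorem, near this point $B$ is a smooth non-vanishing function times a function that is a monic polynomial of fixed degree on each line parallel to $e$.

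For some $e$, (6.4) therefore forces $z$ to lie within $O(\delta)$ of a complex root of the polynomial on its line. Fubini's theorem and compactness prove the claim. Since $r\le\operatorname{dist}(\cdot,\mathcal Z)$, it also follows that $\mathcal H^1(\mathcal Z)<\infty$.

**Step 3: Points with zero Hessian are negligible.** Let $\mathcal Z'=\{z\in\mathcal Z:\nabla^2B(z)=0\}$. For $h>0$,
$$0\le B(z)-h|\nabla B(z)|+\tfrac12h^2\sup_{D(z,h)}|\nabla^2B|.$$
Optimising in $h$ shows that $\sqrt B$ is Lipschitz. It also shows that its local Lipschitz constant is as small as we wish on a small neighbourhood of $\mathcal Z'$.

Suppose that $\sqrt B$ is $\mathsf k$-Lipschitz on a disk of fixed radius about $z$, and put $\rho=(\mathsf k^2n)^{-1/4}$ with $n$ large. If $r(z)\le\rho$, then $\sqrt{B(z)}\lesssim\mathsf k\rho$. Hence $n\rho^2\sup_{D(z,\rho)}B\lesssim1$, and so $\mathsf l\gtrsim\rho$. By Step 1,
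$$|\mathcal T_n|\lesssim\min(r^{-2},\rho^{-2}).\tag{6.5}$$
By Step 2 and a dyadic decomposition, the right side has integral $\lesssim\rho^{-1}=\mathsf k^{1/2}n^{1/4}$. A small neighbourhood of $\mathcal Z'$ thus contributes an arbitrarily small multiple of $n^{1/4}$.

**Step 4: The remaining points.** Near a point of $\mathcal Z\setminus\mathcal Z'$, choose Cartesian coordinates $(x,y)$ with $B_{yy}>0$. The equation $B_y=0$ defines a smooth graph $y=y(x)$ that contains the nearby zeros.

Put $\varepsilon=n^{-1/4}$ and $y=y(x)+\varepsilon Y$. Since $r\gtrsim\sqrt B\gtrsim|y-y(x)|$, (6.5) gives $\varepsilon^2|\mathcal T_n|\lesssim(1+Y^2)^{-1}$. If $B(x,y(x))>0$, then $\varepsilon^2\mathcal T_n\to0$ by Step 1.

Suppose instead that $B(x,y(x))=0$. Zeros with invertible Hessian are isolated, hence countable, and we may ignore them. At any other zero the Hessian has rank one, and its kernel is tangent to the graph. Let $\nu$ be the unit normal of the graph. By Lemma 5.2, as in (6.1),
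$$\varepsilon^2\mathcal T_n\to\mathcal T\Big[\tfrac14\,\Delta^2Q(x,y(x))\,(Y\nu_2+\xi\cdot\nu)^2\Big].$$
By (6.3) and (5.1), the integral of this limit over $Y$ is $\mathfrak c_1(\Delta^2Q)^{1/4}/|\nu_2|$. Moreover $dx/|\nu_2|$ is arc length on the graph. For continuous $f$ supported in this neighbourhood, dominated convergence gives
$$n^{-1/4}\int f\,\mathcal T_n\,dA\to\mathfrak c_1\int_{\mathcal Z}f\,(\Delta^2Q)^{1/4}\,d\mathcal H^1 .$$
Away from $\mathcal Z$, $\mathcal T_n$ is bounded. Take a partition of unity, shrink the neighbourhood in Step 3, and apply Proposition 5.5. ∎

## 7 Discussion and outlook

Proposition 5.5 separates the free energy into an edge term and the integral of a local density. This explains why the constant found for circles in [1] governs every critical curve, acting as a line tension proportional to $\gamma^{1/(2m+2)}$.

We have worked with $C^\infty$ potentials, whereas [1] states its theorem for $C^6$ and its conjecture for $C^{2m+4}$. We have not tracked the number of derivatives needed, and we have not addressed the conjectures of [1] on the correlation kernel.

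Our method also leaves out disconnected droplets, zeros on $\partial\mathbb S$, and the double scaling regime in which the gap opens. In the last case $\Delta Q$ changes sign, so the positivity used in Lemma 5.2 would need a substitute.

## Appendix A. Quoted results

**(T1) Pointwise bound.** If $\Phi$ is $C^2$ near a compact set $K$ and $f$ is holomorphic on a fixed neighbourhood of $K$, then $|f|^2e^{-n\Phi}\lesssim n\int|f|^2e^{-n\Phi}dA$ on $K$. This is the sub-mean value inequality on disks of radius $n^{-1/2}$.

**(T2) Hörmander's estimate** [10]. Let $\varphi$ be subharmonic on $\mathbb C$, with $\partial\bar\partial\varphi\ge c>0$ on an open set outside which the function $F$ vanishes. Then $\bar\partial v=F$ has a solution with
$$\int|v|^2e^{-\varphi}dA\le c^{-1}\int|F|^2e^{-\varphi}dA,$$
provided the right side is finite.

**(T3) Bergman density** [18, 16]. Let $\Phi$ be a smooth metric of positive curvature on $\mathcal O(d)$, and let $K_n=\sum_j|f^{(j)}|^2e^{-n\Phi}$ for an orthonormal basis $f^{(j)}$ of $\mathcal V_n$. Then $K_n\,dA$ has a complete expansion in powers of $1/n$, uniformly on the sphere and in compact smooth families of such metrics. It begins
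$$K_n=n\varrho+\frac18\Delta u+\frac1{96n}\Delta\Big(\frac{\Delta u}\varrho\Big)+\cdots.$$

**(T4) Feynman–Kac–Itô formula** [22, 11]. Let $H=\nabla^*\nabla+b$ act on a Hermitian line bundle over the plane or the sphere, with $b\ge0$ smooth. Then $e^{-tH}(z,z)$ is the scalar heat kernel at $(z,z)$ times an average over Brownian loops at $z$ of duration $t$. The quantity averaged is $e^{-\int b}$ times the inverse holonomy of the loop.

**(T5) Summation formulas.** For $e\in C^\infty[0,1]$ vanishing near $0$, the Euler–Maclaurin formula gives a complete expansion
$$\sum_{k=1}^ne(k/n)\sim n\int_0^1e+\frac{e(1)}2+\frac{e'(1)}{12n}+\cdots.$$
Besides Stirling's series, we use Barnes' series
$$\sum_{k=1}^n\log(k-1)!\equiv\frac{n^2}2\log n+\frac n2\log2\pi-\frac{\log n}{12}+\zeta'(-1).$$

**(T6) Leading order** [13, 21]. As $n\to\infty$, $n^{-2}\log Z_n\to-I_Q[\mu_Q]$.
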